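\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\hypersetup{colorlinks=true,allcolors=blue}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\lcm}{lcm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Schur indices and the Mumford--Tate conjecture]{Abelian varieties whose Schur index forces the Mumford--Tate conjecture}
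\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an abelian variety of dimension $g$ over a number field. We prove the Mumford--Tate conjecture for $A$ when its endomorphism algebra contains a division algebra of dimension $2g$ whose Schur index is a prime power. We also prove it, outside two explicit families of dimensions, when the endomorphism algebra is a noncommutative division algebra with imaginary quadratic center. The proofs compare the Brauer class of the endomorphism algebra with the weights of the $\ell$-adic monodromy group. They rest on a theorem of Tits and on the Frobenius tori of Serre and Pink.
\end{abstract}

\maketitle

\section{Introduction}

Consider an abelian variety $A$ of dimension $g$ over a number field $k\subset\CC$, and write $\End^0(A)$ for $\End(A_{\bar k})\otimes\QQ$. Let $G$ be the Mumford--Tate group of $V=H^1(A(\CC),\QQ)$. For a prime $\ell$, let $G_\ell$ be the identity component of the Zariski closure of the image of Galois in $\GL(V\otimes\QQ_\ell)$. The Mumford--Tate conjecture predicts that $G_\ell=G_{\QQ_\ell}$ for every $\ell$. Our first result is the following.

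\begin{theorem}\label{theorem:main}
Suppose that $\End^0(A)$ contains a division algebra of dimension $2g$ over $\QQ$ whose Schur index is a prime power. Then the Mumford--Tate conjecture holds for $A$.
\end{theorem}

For Schur index $1$ the hypothesis says that $A$ has complex multiplication, and the result is due to Pohlmann \cite{pohlmann}. Abelian varieties with an action of a noncommutative division algebra of dimension $2g$ are parametrized by the simple Shimura varieties of Kottwitz \cite{kottwitz}. When the index is a prime power, Theorem~\ref{theorem:main} settles the conjecture at every algebraic point of these varieties, for every center and every signature.

If the center is imaginary quadratic, the algebra can be much smaller and its index can be arbitrary. In this case the two embeddings of the center occur in $H^0(A_{\bar k},\Omega^1)$ with multiplicities $mr$ and $ms$, where $m$ is the Schur index. The pair $(r,s)$ is the signature of $A$.

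\begin{theorem}\label{theorem:quadratic}
Suppose that $\End^0(A)$ is a division algebra of Schur index $m\geq2$ with imaginary quadratic center. Assume that $g/m$ has neither of the following forms:
\begin{enumerate}[(i)]
\item $a^j$, where $j\geq 2$ and $m$ divides $a$;
\item $\binom aj$, where $2\leq j\leq a-2$ and $m$ divides $a/\gcd(a,j)$.
\end{enumerate}
Then the Mumford--Tate conjecture holds for $A$. If moreover $r\neq s$, then the Tate conjecture holds for all powers of $A$, in every codimension.
\end{theorem}

The numerical assumption holds whenever $g<m^2(m-1)/2$, and whenever $g=m^2$.

The difficulty in both theorems is to exclude that $G_\ell$ acts through a tensor product, an exterior power or a spin representation. Such subgroups can have the same commutant as $G$ and contain cocharacters with the right multiplicities. However, their derived groups contain few scalars. By a theorem of Tits, the number of these scalars kills the Brauer class of $\End^0(A)$ at the places over $\ell$. This number can be read off from the eigenvalues of a single Frobenius element, so it is independent of $\ell$, and it must be a multiple of the global Schur index. This is Theorem~\ref{theorem:divisibility}, from which both results follow.

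We do not prove the conjecture for all abelian varieties with noncommutative endomorphisms. The method says nothing when the subgroup to be excluded is compatible with the Brauer class, as in the families (i) and (ii). It also falls short of removing the prime power hypothesis from Theorem~\ref{theorem:main}, because of tensor products of factors of coprime dimensions. Theorem~\ref{theorem:general} lists the cases left open for an arbitrary center.

The closest earlier results are those of Pink and Vasiu. Pink \cite{pink} proved the conjecture when $\End^0(A)=\QQ$, unless $2g$ is one of certain perfect powers or binomial coefficients. Vasiu \cite{vasiu} proved it for groups of type $A$ under conditions on the signatures; the case of a coprime signature goes back to the arguments of Serre \cite{serre79} and Ribet \cite{ribet}. Quaternion algebras over totally real fields are treated in \cite{bgk1,bgk2}, under a parity condition on the dimension. Criteria based on dimensions and signatures cannot decide the cases in which these numbers match those of a smaller group, and to our knowledge these cases of our theorems are new. For example, let $g=20$, let $\End^0(A)$ be a quaternion algebra over an imaginary quadratic field, and let the signature be $(4,6)$. This is the signature of the exterior square of $\mathrm U(1,4)$, yet Theorem~\ref{theorem:quadratic} gives both conjectures. Likewise, Theorem~\ref{theorem:main} covers index $16$ and signature $(8,8)$, which matches a half-spin representation of type $D_5$. Abelian varieties with these invariants exist over $\CC$ by \cite{shimura}, and over number fields by specialization \cite{noot}.

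In Section~\ref{section:weights} we collect the known results that we use. We then construct a set of weights common to all the groups $G_\ell$ in Section~\ref{section:common}, and bound the Schur index in terms of it in Section~\ref{section:bound}. The two theorems are proved in Section~\ref{section:proofs}.

\subsection*{Notation}

The Schur index of a central simple algebra is the degree of the division algebra in its Brauer class. Subalgebras contain the identity. We view $k\subset\Qb\subset\CC$.

Unless stated otherwise, $A$ is geometrically simple. We put $D=\End^0(A)$, and denote its center by $E$ and its Schur index by $m$. The commutant $C=\End_D(V)$ is central simple over $E$, of Schur index $m$; we denote its degree by $n$. As a module over $C\otimes\Qb$,
\[
V\otimes\Qb\simeq\bigoplus_{\tau\colon E\to\Qb}W_\tau^{\oplus m},\qquad \dim W_\tau=n.
\]
We keep the name $W_\tau$ after extending scalars. The $\tau$-eigenspace of $H^0(A_{\Qb},\Omega^1)$ has dimension $mr_\tau$ for an integer $r_\tau$, and $r_\tau+r_{\bar\tau}=n$. We put $\Sigma=\{\tau: 0<r_\tau<n\}$. By Albert's classification $E$ is totally real or CM, and it is CM if $m\geq3$.

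\section{Weights of the monodromy groups}\label{section:weights}

We are free to enlarge $k$. We assume that all endomorphisms of $A$ are defined over $k$, and that the Zariski closure of the image of Galois is connected for every $\ell$ \cite{serreletters}. We will use the following facts.

\begin{enumerate}[(F1)]
\item $G_\ell\subseteq G_{\QQ_\ell}$ \cite{deligne82}.
\item $G_\ell$ is reductive, and its commutant on $V\otimes\QQ_\ell$ is spanned by the endomorphisms of $A$ \cite{faltings}. Hence the $W_\tau$ are irreducible and pairwise non-isomorphic representations of $G_\ell$ over $\Qb_\ell$.
\item The rank of $G_\ell$ is independent of $\ell$. For a set of primes of $k$ of density $1$, the eigenvalues of Frobenius generate a free abelian subgroup of $\Qb^\times$ of this rank \cite{serreletters,lp97}.
\item The centers of $G_\ell$ and $G_{\QQ_\ell}$ have the same identity component \cite[Theorem~1.3.1]{vasiu}, \cite{uy}.
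\item If $G_\ell=G_{\QQ_\ell}$ for one prime $\ell$, then this holds for all $\ell$ \cite[Theorem~4.3]{lp95}.
\end{enumerate}

Fact (F1) and the first sentence of (F2) hold for all abelian varieties over finitely generated subfields of $\CC$. A polarization shows that $W_{\bar\tau}$ is dual to $W_\tau$ as a representation of $G^{\mathrm{der}}$.

Brauer classes enter through the next result. On the Hodge-theoretic side, constraints of this kind are part of Satake's classification of rational symplectic representations \cite{satake}.

\begin{theorem}[Tits]\label{theorem:tits}
Let $S$ be a connected semisimple group over a field $F$ of characteristic zero, and let $B$ be a central simple $F$-algebra. Let $S\to\GL_1(B)$ be a homomorphism over $F$ which becomes an irreducible representation over $\bar F$. If the center of $S$ acts by a character of order dividing $c$, then $c[B]=0$ in $\Br(F)$.
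\end{theorem}
\begin{proof}
The class $[B]$ depends only on the central character, and the resulting map from Galois-invariant characters of the center to $\Br(F)$ is a homomorphism. See \cite[\S3]{tits} or \cite[\S27]{kmrt}.
\end{proof}

\subsection{Finding a common set of weights}\label{section:common}

By (F3) we can choose a prime $\fp$ of good reduction with $k_\fp=\QQ_p$, such that the eigenvalues of the Frobenius endomorphism $\pi$ of $A_\fp$ generate a free abelian group $X\subset\Qb^\times$ whose rank is that of the $G_\ell$. We write $X$ additively. It carries an action of $\Gal(\Qb/\QQ)$. For each $\ell$ we fix an embedding $\Qb\to\Qb_\ell$, which for $\ell=p$ we take to induce $\fp$.

The next two lemmas adapt arguments of Serre and Pink \cite[\S3]{pink}. We give the proofs because we need to keep track of the action of $E$.

\begin{lemma}\label{lemma:weights}
There are multisets $\Omega_\tau\subset X$ with the following properties.
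\begin{enumerate}
\item $\sigma\Omega_\tau=\Omega_{\sigma\tau}$ for all $\sigma\in\Gal(\Qb/\QQ)$.
\item For every $\ell$, including $\ell=p$, the group $G_{\ell,\Qb_\ell}$ has a maximal torus $T_\ell$ with character group $X$, whose weights on $W_\tau$ are $\Omega_\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\ell\ne p$, let $\varphi_\ell\in G_\ell(\QQ_\ell)$ be a geometric Frobenius element at $\fp$. For $\ell=p$, every algebraic representation of $G_p$ is crystalline at $\fp$, and $D_{\mathrm{cris}}$ is a $\QQ_p$-valued fiber functor on these representations. It takes $V\otimes\QQ_p$ to $H^1_{\mathrm{cris}}(A_\fp)[1/p]$ with its Hodge filtration \cite{fontaine}. Fix an isomorphism over $\Qb_p$ between this functor and the forgetful one. It commutes with $D$, and it turns the crystalline Frobenius into an element $\varphi_p\in G_p(\Qb_p)$.

In all cases $\varphi_\ell$ is the action of $\pi$ on a first cohomology group of $A_\fp$. It is therefore semisimple, and it generates a Zariski dense subgroup of a diagonalizable group $T_\ell$ with character group $X$. By the choice of $\fp$, this is a maximal torus.

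For $e\in E$ and $i\geq0$, the trace of $e\pi^i$ on cohomology is a rational number that does not depend on $\ell$ \cite{km}. Write it as $\Tr_{E/\QQ}(ea_i)$, with $a_i\in E$ independent of $e$. Then the trace of $\varphi_\ell^i$ on $W_\tau$ is $\tau(a_i)/m$. So the multiset $\Omega_\tau$ of eigenvalues of $\varphi_\ell$ on $W_\tau$ is independent of $\ell$, and it satisfies (1).
\end{proof}

The Hodge filtration on $D_{\mathrm{cris}}$ is split by a cocharacter of $G_{p,\Qb_p}$ \cite[IV.2]{saavedra}. Let $\mu\in\Hom(X,\ZZ)$ be a conjugate of it which lands in $T_p$. Then $\mu$ takes the value $1$ on $r_\tau$ elements of $\Omega_\tau$, and the value $0$ on the others. Let $\Gamma\subseteq\GL(X)$ be the group generated by $\Gal(\Qb/\QQ)$ and the Weyl group of $(G_p,T_p)$. It permutes the $\Omega_\tau$.

\begin{lemma}\label{lemma:span}
The orbit $\Gamma\mu$ spans $\Hom(X,\QQ)$.
\end{lemma}
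\begin{proof}
Let $X_0\subseteq X$ be the annihilator of $\Gamma\mu$, and let $\chi\in X_0$. Let $R$ be the irreducible representation of $G_p$ with extremal weight $\chi$, realized over a finite extension $L\subset\Qb_p$ of $\QQ_p$. Its weights lie in the convex hull of the Weyl orbit of $\chi$, so $\mu$ acts trivially on $R\otimes_L\Qb_p$.

Regard $R$ as a representation over $\QQ_p$. The graded pieces of $D_{\mathrm{cris}}(R)$ are $L$-vector spaces, and those of nonzero degree vanish after applying $\otimes_L\Qb_p$. Hence they vanish. By weak admissibility, all eigenvalues of Frobenius on $D_{\mathrm{cris}}(R)$ are $p$-adic units. In particular the algebraic number $\chi$ is a unit in $\Qb_p$.

As $X_0$ is Galois-stable, $\chi$ is a unit at all places over $p$. It is a product of Weil $p$-numbers and their inverses, so it is a unit at the other finite places, and its complex absolute values are all equal. Thus $\chi$ is a root of unity. Since $X$ is torsion-free, $X_0=0$.
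\end{proof}

Let $\fh$ be the Lie algebra of $G_p^{\mathrm{der}}$ over $\Qb_p$, and fix an embedding $\tau$. The image of $\fh$ in $\mathfrak{sl}(W_\tau)$ is a product of simple algebras $\fh_1,\dots,\fh_t$. Accordingly,
\begin{equation}\label{eq:tensor}
W_\tau=W_1\otimes\dots\otimes W_t,\qquad \Omega_\tau=b+\Omega_1+\dots+\Omega_t .
\end{equation}
Here $b\in X\otimes\QQ$ is the barycenter of $\Omega_\tau$, and $\Omega_i$ is the multiset of weights of $W_i$. It spans the subspace $U_i\subseteq X\otimes\QQ$ generated by the roots of $\fh_i$. We put $n_i=\dim W_i$ and $U=\bigoplus_iU_i$.

\begin{lemma}\label{lemma:factors}
For $\nu\in\Gamma\mu$, let $r(\nu)$ be the number of elements of $\Omega_\tau$ on which $\nu=1$.
\begin{enumerate}
\item The numbers $r(\nu)$ are exactly the numbers $r_{\tau'}$, where $\tau'$ runs over the embeddings of $E$.
\item If $r(\nu)\in\{0,n\}$, then $\nu$ vanishes on $U$. Otherwise $\nu$ is nonzero on exactly one $U_i$, it takes two values on $\Omega_i$, and $n/n_i$ divides $r(\nu)$.
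\item For every $i$, some $\nu\in\Gamma\mu$ is nonzero on $U_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $\Gamma$ permutes the $\Omega_{\tau'}$ transitively. This gives (1), and shows that $\nu$ takes only the values $0$ and $1$ on $\Omega_\tau$. If $\nu$ is nonzero on $U_i$, then it is nonconstant on $\Omega_i$, because $\Omega_i$ has barycenter $0$. If this happened for two indices, $\nu$ would take at least three values on $\Omega_\tau$. Now (2) follows from \eqref{eq:tensor}, and (3) from Lemma~\ref{lemma:span}.
\end{proof}

So each $\fh_i$ contains a semisimple element with exactly two eigenvalues on $W_i$. Such representations are classified in \cite{serre79}; see also \cite[\S4]{pink}. They are minuscule: their weights have multiplicity one and form one Weyl orbit. In particular $\Omega_\tau$ is a set. The table lists them, together with the multiplicities of the two eigenvalues and the order $c_i$ of the central character.
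\begin{equation}\label{eq:table}
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|l|c|c|c}
&(\fh_i,W_i)&n_i&\text{multiplicities}&c_i\\ \hline
\mathrm{I}&\mathfrak{sl}_a,\ \text{standard or dual}&a&\text{any}&a\\
\mathrm{II}&\mathfrak{sl}_a,\ \bigwedge^j,\ 2\le j\le a-2&\binom aj&\binom{a-1}{j-1},\ \binom{a-1}j&a/\gcd(a,j)\\
\mathrm{III}&\mathfrak{so}_{4j+2},\ \text{half-spin},\ j\geq2&4^j&\text{equal}&4\\
\mathrm{IV}&\text{self-dual, of type $B$, $C$ or $D$}&\geq4&\text{equal}&2
\end{array}
\end{equation}
In every row $c_i$ divides $n_i$, and $c_i=n_i$ only in row I.

\subsection{Bounding the Schur index}\label{section:bound}

The decomposition \eqref{eq:tensor} concerns the group $G_p$, whereas $D$ ramifies at primes unrelated to $p$. The set $\Omega_\tau$ connects the two.

\begin{theorem}\label{theorem:divisibility}
Suppose that $E$ is a CM field. Then $m$ divides $\lcm(c_1,\dots,c_t)$.
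\end{theorem}
\begin{proof}
Let $\Omega$ be a finite nonempty subset of a $\QQ$-vector space, with barycenter $b$. Let $\Lambda$ be the group generated by the differences of elements of $\Omega$. The class of $\omega-b$ modulo $\Lambda$ is the same for all $\omega\in\Omega$, and we call its order $c(\Omega)$.

Suppose that $\Omega$ is the set of weights of an irreducible representation of a connected reductive group. Then $\Lambda$ is the root lattice of the simple factors that act nontrivially, because each of their roots is a difference of two weights. The point $b$ is Weyl-invariant and $\omega-b\in\Lambda\otimes\QQ$, so $\omega-b$ is the restriction of $\omega$ to the derived group. Therefore $c(\Omega)$ is the order of the character by which the center of the derived group acts.

Put $c=c(\Omega_\tau)$. Applying this description to $G_p$ gives $c=\lcm(c_1,\dots,c_t)$. By Lemma~\ref{lemma:weights}(1), we have $c(\Omega_{\tau'})=c$ for every $\tau'$. By Lemma~\ref{lemma:weights}(2), the center of $G_\ell^{\mathrm{der}}$ therefore acts on $W_{\tau'}$ by a character of order $c$, for all $\ell$ and all $\tau'$.

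Let $\lambda$ be a place of $E$ over $\ell$. Since $G_\ell$ commutes with $D$, the projection $C\otimes_\QQ E_\lambda\to C\otimes_EE_\lambda$ gives a homomorphism
\[
G^{\mathrm{der}}_{\ell,E_\lambda}\longrightarrow\GL_1(C\otimes_EE_\lambda)
\]
over $E_\lambda$. Over $\Qb_\ell$ it becomes one of the irreducible representations $W_{\tau'}$. By Theorem~\ref{theorem:tits}, $c[C\otimes_EE_\lambda]=0$. This holds at every finite place, and $E$ has no real places. By the Albert--Brauer--Hasse--Noether theorem, $c[C]=0$ in $\Br(E)$, and the order of $[C]$ equals its Schur index $m$.
\end{proof}

\section{Proof of the main theorems}\label{section:proofs}

We first show that it is enough to treat the $W_\tau$ one at a time. The argument changes the Hodge structure by a CM twist. This device is due to Deligne \cite[2.3]{deligne79}, and was applied to the Mumford--Tate conjecture in \cite{vasiu,commelin}.

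\begin{proposition}\label{proposition:goursat}
If $\fh$ surjects onto $\mathfrak{sl}(W_\tau)$ for every $\tau$, then the Mumford--Tate conjecture holds for $A$.
\end{proposition}
\begin{proof}
Let $\fg\supseteq\fh$ be the Lie algebra of $G^{\mathrm{der}}$ over $\Qb_p$. By (F4) and (F5), it suffices to show that $\fh=\fg$. Both are zero if $n=1$, so assume $n\geq2$. Both algebras embed in $\prod_\tau\mathfrak{sl}(W_\tau)$ and surject onto each factor, so they are products of copies of $\mathfrak{sl}_n$. For each of them, the same simple factor acts on $W_\tau$ and $W_{\tau'}$ if and only if $W_{\tau'}$ is isomorphic to $W_\tau$ or to its dual $W_{\bar\tau}$. Write $\tau\sim\tau'$ if $W_\tau\simeq W_{\tau'}$ as $\fh$-modules. We have to show that they are then isomorphic as $\fg$-modules.

We have $\tau\sim\tau'$ if and only if $\Omega_{\tau'}$ is a translate of $\Omega_\tau$. So the relation is Galois-invariant. Moreover, if $\tau\sim\tau'$ and $\tau\in\Sigma$, then $\mu$ takes both values $0$ and $1$ on each of the two sets. It must vanish on the translation vector, and so $r_{\tau'}=r_\tau$.

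Choose an imaginary quadratic field $K$ that does not embed in $E$, and an embedding $\iota_0\colon K\to\Qb$. The embeddings of the CM field $E'=E\otimes K$ are the pairs $(\tau,\iota)$. Define
\[
r'(\tau,\iota)=
\begin{cases}
r_\tau&\text{if }\tau\in\Sigma,\\
n&\text{if }\tau\notin\Sigma\text{ and }\iota=\iota_0,\\
0&\text{if }\tau\notin\Sigma\text{ and }\iota\neq\iota_0,
\end{cases}
\qquad
\varepsilon(\tau,\iota)=\frac{r'(\tau,\iota)-r_\tau}{n}\in\{0,\pm1\}.
\]
By the previous paragraph,
\begin{equation}\label{eq:constant}
r'(\sigma\tau,\sigma\iota_0)=r'(\sigma\tau',\sigma\iota_0)\qquad\text{for }\tau\sim\tau'\text{ and }\sigma\in\Gal(\Qb/\QQ).
\end{equation}
Since $\varepsilon$ changes sign under complex conjugation, there is a Hodge structure of weight $0$ on $E'$ whose $(\tau,\iota)$-line has type $(\varepsilon,-\varepsilon)$. It is polarized by $\Tr(\xi x\bar y)$ for a totally real $\xi$ with suitable signs. The tensor product $V'=V\otimes_EE'$ is then polarizable, and by construction it has type $\{(1,0),(0,1)\}$. Hence $V'=H^1(B(\CC),\QQ)$ for an abelian variety $B$, defined over a finitely generated extension of $k$ in $\CC$.

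Let $T$ be the torus $E'^\times$ over $\QQ$. The Hodge cocharacter of $V'$ is that of $V$ times a cocharacter of $T$. It follows that $\MT(B)\cdot T=G\cdot T$ in $\GL(V')$, so that $\MT(B)^{\mathrm{der}}=G^{\mathrm{der}}$. It also follows that
\[
\MT(A\times B)\subseteq\{(x,xy): x\in G,\ y\in T\}.
\]
Let $H$ be the connected $p$-adic monodromy group of $A\times B$. It surjects onto $G_p$, and it lies in $\MT(A\times B)_{\QQ_p}$ by (F1). So the $(\tau,\iota_0)$-eigenspace of $V'\otimes\Qb_p$ is a sum of $m$ copies of a representation $W'_\tau$ of $G\cdot T$, on which $H$ acts by a twist of $W_\tau$ by a character.

Suppose that $\tau\sim\tau'$. Then $W'_{\tau'}\simeq W'_\tau\otimes\theta$ for a character $\theta$ of $H$, and $\theta^n$ is the restriction of $\delta=\det W'_{\tau'}/\det W'_\tau$. By \eqref{eq:constant}, all Galois conjugates of $\delta$ are trivial on the Hodge cocharacter of $V'$. Thus $\delta$ is trivial on $\MT(B)$, and $\theta=1$ because $H$ is connected. By (F2) for $B$, every $H$-equivariant endomorphism of $V'\otimes\Qb_p$ commutes with $\MT(B)$. Hence $W'_\tau\simeq W'_{\tau'}$ as representations of $\MT(B)$, and so $W_\tau\simeq W_{\tau'}$ as $\fg$-modules.
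\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
For the moment $A$ need not be simple. Let $\Delta\subseteq\End^0(A)$ be the given division algebra, and let $q$ be its Schur index. The space $V$ has dimension $1$ over $\Delta$, so $\Delta'=\End_\Delta(V)$ is a division algebra of index $q$. The commutant $C$ of $\End^0(A)$ is a subalgebra of $\Delta'$, hence a division algebra. It follows that $A_{\bar k}$ is isogenous to a power of a simple abelian variety. Replacing $A$ by this simple factor changes neither $C$ nor the validity of the conjecture. Since $C$ is a division algebra, we now have $n=m$.

Let $F$ be the compositum in $\Delta'$ of $E$ and the center of $\Delta'$. Then $C\otimes_EF$ embeds in the centralizer of $F$, which is a central simple $F$-algebra of degree dividing $q$ (cf.\ \cite[Lemmas~2.3 and~2.5]{florit}). So $m$ divides $q$.

We check the hypothesis of Proposition~\ref{proposition:goursat}. For $n\leq2$ it follows from the irreducibility of $W_\tau$. For $n=m\geq3$, the field $E$ is CM, and $n$ divides $\lcm(c_1,\dots,c_t)$ by Theorem~\ref{theorem:divisibility}. As $n$ is a prime power, it divides one of the $c_i$. But $c_i$ divides $n_i$, which divides $n$. Therefore $t=1$ and $c_1=n_1=n$, which places us in row I of \eqref{eq:table}.
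\end{proof}

When $E$ is imaginary quadratic, the factors in \eqref{eq:tensor} cannot be unrelated. The following lemma is a variant of an argument of Pink \cite[\S5]{pink} for $D=\QQ$.

\begin{lemma}\label{lemma:power}
Suppose that $E$ is imaginary quadratic and $t\geq2$. Then $n=a^j$ for some $j\geq2$ and some $a$ divisible by all the $c_i$.
\end{lemma}
\begin{proof}
Let $P$ be the convex hull of $\Omega_\tau-b$. It is the product of the convex hulls of the $\Omega_i$, and it has $n$ vertices because $W_\tau$ is minuscule. Consider the direct sum decompositions of $U$ in which the direction of each edge of $P$ lies in some summand. The edge directions span $U$, so any two such decompositions have a common refinement of the same kind. We call the summands of the finest one \emph{blocks}. Each $U_i$ is a sum of blocks.

Complex conjugation sends a Frobenius eigenvalue $\alpha$ to $p/\alpha$, so $\Omega_{\bar\tau}$ is a translate of $-\Omega_\tau$. As $\Gamma$ permutes $\Omega_\tau$ and $\Omega_{\bar\tau}$, each of its elements preserves $U$ and maps $P$ to $\pm P$. Hence $\Gamma$ permutes the blocks. If a reflection $w$ moves a block, then $w-1$ is injective on it, so the block is a line. The Weyl group is generated by reflections and acts irreducibly on each $U_i$. Therefore every block of dimension at least $2$ is one of the $U_i$.

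By Lemma~\ref{lemma:factors}, $\mu$ is nonzero on exactly one $U_i$, say $U_1$. By Lemma~\ref{lemma:span}, every block is $\Gamma$-conjugate to a block on which $\mu$ is nonzero, hence to a block inside $U_1$. There are two cases.
\begin{itemize}
\item $U_1$ is a block of dimension at least $2$. Then the blocks are the $U_i$, and $\Gamma$ permutes them transitively. It follows that all the $\Omega_i$ have the same cardinality $a$. So $n=a^t$, and each $c_i$ divides $n_i=a$.
\item All blocks are lines. The direction of a facet of $P$ is spanned by edge directions, so $P$ is a box and $n=2^{\dim U}$. Each $\Omega_i$ is then symmetric about the origin. So each $W_i$ is self-dual, and $c_i$ divides $2$. \qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:quadratic}]
Here $n=g/m\geq m\geq 2$. If $t\geq2$, then $n$ has the form (i) by Lemma~\ref{lemma:power} and Theorem~\ref{theorem:divisibility}. So $t=1$, and $m$ divides $c_1$. In \eqref{eq:table}, row II would give the form (ii), and row III would give the form (i) with $a=4$.

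In row IV we have $r=s$, so the character $\det W_{\bar\tau}/\det W_\tau$ is trivial on $G$. Since $W_\tau$ is self-dual over $\fh$, we also have $W_{\bar\tau}\simeq W_\tau\otimes\theta$ for a character $\theta$ of $G_p$. Taking determinants gives $\theta^n=1$, so $\theta=1$, which contradicts (F2). Only row I remains, and Proposition~\ref{proposition:goursat} gives the Mumford--Tate conjecture.

Let $L\supseteq G$ be the group of elements of $\GL_1(C)$ that preserve a polarization up to a scalar. Over $\Qb$ it is isomorphic to $\GL_n\times\mathbb G_m$, and we have shown that $G$ contains $L^{\mathrm{der}}$. The characters $\det W_\tau$ and $\det W_{\bar\tau}$ take the values $(r,s)$ on the Hodge cocharacter, and $(s,r)$ on its complex conjugate. If $r\ne s$ these vectors are independent, so $G=L$. The $L$-invariant classes on the powers of $A$ are generated by divisor classes \cite{milne}. As $G_\ell=L_{\QQ_\ell}$, the same is true of the Tate classes, which are therefore algebraic.
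\end{proof}

We end with the statement for an arbitrary center.

\begin{theorem}\label{theorem:general}
Let $A$ be geometrically simple with $m\geq3$. The Mumford--Tate conjecture holds for $A$, except possibly in the following cases.
\begin{enumerate}[(a)]
\item $n=aa'$ with $a,a'>1$ and $m\mid\lcm(a,a')$. Each $r_\tau$ with $\tau\in\Sigma$ is divisible by $a$ or by $a'$, and each of $a$ and $a'$ divides at least one of them.
\item $n=\binom aj$ with $2\leq j\leq a-2$ and $m\mid a/\gcd(a,j)$. Each $r_\tau$ with $\tau\in\Sigma$ equals $\binom{a-1}{j-1}$ or $\binom{a-1}j$.
\item $n=4^j$ with $j\geq2$ and $m=4$. Each $r_\tau$ with $\tau\in\Sigma$ equals $n/2$.
\end{enumerate}
If $\dim_\QQ D=2g$, then only (a) can occur, and only with $a$ and $a'$ coprime.
\end{theorem}
\begin{proof}
By Proposition~\ref{proposition:goursat}, we may choose $\tau$ such that $\fh$ does not surject onto $\mathfrak{sl}(W_\tau)$. If $t\geq2$, put $a=n_1$ and $a'=n/n_1$. Then (a) follows from Theorem~\ref{theorem:divisibility} and Lemma~\ref{lemma:factors}. If $t=1$, then $m$ divides $c_1$, which excludes row IV of \eqref{eq:table}. By Lemma~\ref{lemma:factors}(1), rows II and III give (b) and (c).

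Finally, $\dim_\QQ D=2g$ means that $m=n$. This is incompatible with (b) and (c), and in (a) it forces $\lcm(a,a')=aa'$.
\end{proof}

\end{document}
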